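\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{tr}

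\begin{document}
\title{\normalsize\textbf{LONG NODAL LINES, PIVOTAL SADDLES\\ AND THE GEOMETRY OF THE RANDOM PLANE WAVE}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the large-scale connectivity of the nodal set of Berry's random plane wave. Our main result states that the number of nodal lines crossing an annulus of radii $r$ and $2r$ is $O(r^{2/3+\eps})$ in $L^2$, whereas the Kac--Rice formula gives the order $r$. This yields explicit bounds for exponents of the Bogomolny--Schmit percolation picture, at the critical level itself. Nodal domains of diameter at least $r$ have density $O(r^{-4/3+\eps})$, and a nodal line issued from the boundary of a half-plane reaches depth $r$ with probability $O(r^{-1/3+\eps})$. We also obtain a two-term Nazarov--Sodin law on every convex body, with a perimeter term and remainder $O(r^{2/3+\eps})$. The proof uses neither the FKG inequality nor box-crossing estimates. If many crossings were likely, Gaussian isoperimetry would provide two nearby waves whose nodal lines form a grid. We show that a wave has too few pivotal saddles to support such a grid.
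\end{abstract}

\paragraph{Notation.} We write $B(x,r)$ for the open disc of centre $x$ and radius $r$, and identify $\R^2$ with $\C$. A \emph{cell} is a closed unit square of the lattice $\Z^2$. Given an integer $R$, a \emph{tile} is a closed square of side $R$ of the lattice $R\Z^2$, and $\Lambda:=\log R$. The area and the perimeter of a convex body $D$ are $|D|$ and $\per(D)$. Matrices and operators carry the operator norm, and $\norm{\cdot}_p$ is the norm of $L^p(\Prob)$.

The relations $a\ll b$ and $a=O(b)$ mean that $|a|\le Cb$, where $C$ may depend on the fixed parameters $\eps$ and $k$ introduced below. The symbol $o(\cdot)$ refers to $R\to\infty$.

\tableofcontents

\section{Introduction}
Berry's \emph{random plane wave} \cite{Ber77} is the centred Gaussian field $f$ on $\R^2$ with covariance $J_0(|x-y|)$. It solves $\Delta f+f=0$ and is the standard local model for high-energy Laplace eigenfunctions. Its \emph{local} geometry is well understood. Quantities such as the nodal length or the total variation are integrals of functions of $f$ and $\nabla f$, and can be analysed by Wiener chaos expansions. See \cite{NPR19}, and \cite{Not21} for expansions adapted to any dimension and codimension.

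Such expansions say little about the way in which the pieces of the nodal set $Z=f^{-1}(0)$ are connected. Bogomolny and Schmit \cite{BS02,BS07} conjectured that, on large scales, $Z$ behaves like the interfaces of critical Bernoulli percolation. A basic quantity in this picture is
\[
N_r:=\#\big\{\text{components of } Z\cap\{r\le|x|\le2r\}\text{ joining the two boundary circles}\big\}.
\]
For Bernoulli percolation the analogue of $N_r$ has bounded moments (see \cite{Aiz97}). Box-crossing estimates and their consequences are available for fields with positive and rapidly decaying covariance, see \cite{BG17,Ver24} and the survey \cite{Bel23}. The kernel $J_0$ changes sign and decays like $|x|^{-1/2}$, and these methods do not apply to it. Muirhead, Rivera and Vanneuville \cite{MRV23} proved that zero is the critical level of $f$, but their argument changes the level and gives no crossing estimate for $Z$ itself. Counting zeros on a circle gives $\E[N_r]\ll r$. We now describe our results.

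\begin{enumerate}[label=\textbf{(\alph*)}]
\item In Theorem \ref{ThmMain} we prove that $\norm{N_r}_2\ll r^{2/3+\eps}$. Corollary \ref{CorExp} turns this into bounds on the diameters of nodal domains, on excursions of nodal lines in a half-plane, and on nesting.

\item Nazarov and Sodin \cite{NS09,NS16} proved that the expected number of nodal domains in a window of size $r$ is asymptotically proportional to the area, and Kurlberg and Wigman \cite{KW18} obtained the remainder $O(r)$ for squares. In Theorem \ref{ThmNS} we identify the term of order $r$, for every convex window, with remainder $O(r^{2/3+\eps})$.

\item The proof rests on the following observation. Suppose that $x$ nodal lines run side by side with non-negligible probability. By isotropy the same holds in a transversal direction. By Gaussian isoperimetry, the two pictures are realised by two waves $f$ and $f+v$, where $v$ has essentially bounded Cameron--Martin norm. The two families of lines must cross $x^2$ times, and each crossing requires a saddle of $f$ whose sign is changed by $v$. Fix a threshold $u$. Up to a factor $r^\eps$, at most $u^2r^2$ saddles of height below $u$ matter for connectivity (Proposition \ref{PropPiv}), and $v$ can affect at most $r/u$ higher ones (Proposition \ref{PropRes}). The choice $u=r^{-1/3}$ gives $x^2\ll r^{4/3+\eps}$.

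\item In the absence of box-crossing estimates, nothing is known about the shape of a long nodal line, so that the word ``transversal'' needs an argument. Lemma \ref{LemType} provides one, by computing an intersection number on a torus.
\end{enumerate}

Several ingredients come from earlier work. Gaussian isoperimetry was combined with a count of unstable discs in \cite{NS09}. Saddles of very small height were treated as almost independent edges of a planar graph in \cite{NS20}. Proposition \ref{PropGraph} combines the cluster fluctuation method of Aizenman, Kesten and Newman \cite{AKN87} (see also \cite{GGR88,Cer15}) with Slepian's interpolation \cite{Sle62}. Playing disjoint crossings against transversal ones is classical for lattice flows, see e.g.\ \cite{CC86}.

We do not reach the conjectured bound $\E[N_r]=O(1)$. Nor do we decide whether $Z$ has an unbounded component, a question left open in \cite{MRV23}.

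Section \ref{SecPrel} collects preliminary facts. The results are stated in Section \ref{SecMain} and proved in Section \ref{SecProofs}. Appendix \ref{App} contains two first moment estimates.

\section{Preliminaries}\label{SecPrel}
We fix $\eps\in(0,1/30)$ and an integer $k\ge10$. The integer $R$ is always assumed to be large in terms of $\eps$ and $k$.

\subsection{The random plane wave}
\underline{\textit{Cameron--Martin space.}} The Cameron--Martin space $\HH$ of $f$ consists of the real functions $v(x)=\int_{\mathbb S^1}e^{i\langle x,\theta\rangle}\varphi(\theta)\frac{d\theta}{2\pi}$, with $\norm v_\HH=\norm\varphi_{L^2}$. Translations act unitarily on $\HH$, and $v(x)=\langle v,K_x\rangle_\HH$ with $K_x=J_0(|\cdot-x|)$. For $\rho\ge1$ we have
\begin{equation}\label{AH}
v(y)^2\ll\int_{B(y,1)}v^2,\qquad \int_{B(0,\rho)}v^2\ll\rho\,\norm v_\HH^2 .
\end{equation}
The first bound is the mean value property for the Helmholtz equation, and the second is the Agmon--H\"ormander estimate \cite{AH76}. We also use that $|J_0(d)|\le d^{-1/2}$, and that every derivative of $J_0(|x|)$ is $O(|x|^{-1/2})$.

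Let $\Phi$ be the standard normal distribution function and $U$ the unit ball of $\HH$. The Gaussian isoperimetric inequality \cite{Bor75} states that $\Prob(f\in A+\rho U)\ge\Phi(\Phi^{-1}(\Prob(f\in A))+\rho)$. Consequently, if two sets $A,A'$ both have probability at least $p\in(0,1/2]$, then
\begin{equation}\label{Iso}
\text{there exist } f\in A \text{ and } v\in\HH \text{ with } f+v\in A' \text{ and } \norm v_\HH^2\ll\log(1/p).
\end{equation}

\noindent\underline{\textit{Regular waves.}} Almost surely, $Z$ is a smooth curve which is transversal to any given countable family of lines and circles. We discard the corresponding null sets without mention. Let $\G$ be the set of solutions of $\Delta f+f=0$ such that, in $B(0,20kR)$,
\begin{itemize}
\item all derivatives of order at most $6$ have norm at most $\Lambda$;
\item there are at most $\Lambda^2$ zeros on each side of each cell.
\end{itemize}
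Then
\begin{equation}\label{Good}
\Prob(f\notin\G)\ll R^{-100}.
\end{equation}
Indeed, $f$ extends to an entire function whose supremum on a fixed complex neighbourhood of a cell has Gaussian tails, and $\Prob(|f(0)|\le s)\le s$. Cauchy's estimates give the first condition. Jensen's formula shows that the number of zeros on a side has exponential tails, which gives the second. Counting the zeros on a lattice square inside the annulus, we also find $\norm{N_r}_4\ll r$ for large $r$.

\subsection{Unstable points and saddles}
For $s>0$, a point $y$ is \emph{$s$-unstable} if $|f(y)|\le2s$ and $|\nabla f(y)|\le2s$. Let
\begin{equation}\label{Scales}
R^{-1/3}\le u\le R^{-8\eps},\qquad \delta=\delta(u):=u^{1/4},\qquad \eta=\eta(u):=R^\eps\delta .
\end{equation}
Note that $\Lambda\delta=o(\eta)$ and $u=o(\eta\delta^2)$.

\begin{Def}
A \emph{$u$-flat point} is a $u$-unstable point at which $\norm{\Hess f}<2\eta$. A \emph{$u$-saddle} is a critical point $x$ with $|f(x)|\le3u$ and $\norm{\Hess f(x)}\ge\eta$.
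\end{Def}

Since $\Tr\Hess f=-f$, the eigenvalues at a $u$-saddle are $\pm(1+o(1))a$, with $a=\norm{\Hess f(x)}$. Let $e_+,e_-$ be corresponding unit eigenvectors. The \emph{disc} of $x$ is $B(x,\delta)$. Its \emph{positive ports} are the points $x\pm\delta e_+$, and its \emph{positive diagonal} is the segment between them. Negative ports and the negative diagonal are defined with $e_-$. The \emph{saddles of a tile} $Q$ are those which lie in $Q$ at distance at least $3$ from $\partial Q$.

Let $\psi$ be the time one map of the flow of $\nabla f/(|\nabla f|^2+u^2)^{1/2}$. Trajectories have length at most $1$, and $f$ does not decrease along them.

\begin{Lem}\label{LemLoc}
Let $f\in\G$. The following statements hold in $B(0,10kR)$.
\begin{enumerate}[label=\rm(\roman*)]
\item A $u$-unstable point is $u$-flat or lies within $o(\delta)$ of a $u$-saddle. Distinct $u$-saddles are at distance at least $10\delta$.
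\item On the boundary of the disc of a $u$-saddle $x$, the function $f$ has exactly four zeros. They are simple and separate the four ports. At the positive ports $f>u$, and at the negative ports $f<-u$. Moreover, $f\ge f(x)$ on the positive diagonal and $f\le f(x)$ on the negative one.
\item If $f(y)\ge0$ and $f(\psi(y))\le s$ with $s\ge u$, then the trajectory from $y$ to $\psi(y)$ contains an $s$-unstable point.
\item Let $y$ belong to a tile $Q$, with $f(y)\ge0$ and $\dist(y,\partial Q)\ge5$. Assume that $y$ is at distance more than $1$ from all $u$-flat points, and that it is not in the disc of a $u$-saddle of $Q$. Then $f(\psi(y))>u$.
\end{enumerate}
\end{Lem}
\begin{proof}
At an unstable point which is not flat, both eigenvalues of the Hessian exceed $3\eta/2$ in absolute value. Over a distance $20\delta$ the Hessian varies by $O(\Lambda\delta)=o(\eta)$. The inverse function theorem gives a critical point within distance $O(u/\eta)=o(\delta)$, and this point is a $u$-saddle. For the same reason, $\nabla f$ is injective within distance $10\delta$ of a $u$-saddle. This proves (i).

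On the boundary circle, $f=\frac12a\delta^2(\cos2\vartheta+o(1))$ in the $C^1$ sense. Also, $f$ is convex on the positive diagonal and concave on the negative one. This proves (ii).

Where $|\nabla f|>2s$, the function $f$ increases along the flow at a rate larger than $s$, whence (iii).

If (iv) failed, then by (iii) and (i) the trajectory would come within $o(\delta)$ of a $u$-saddle $x$ of $Q$. It would therefore cross the annulus $\delta/2\le|\cdot-x|\le\delta$, in which $|\nabla f|\ge\eta\delta/4$. Thus $f$ would increase by at least $\eta\delta^2/8>u$, a contradiction.
\end{proof}

\subsection{Intersection numbers modulo two}
A \emph{chain} is a finite sum of paths with coefficients in $\Z/2\Z$. If the boundary of each of two chains $\alpha,\beta$ avoids the support of the other, their intersection number $\alpha\cdot\beta\in\Z/2\Z$ is defined. It is bilinear, it is invariant under homotopies which preserve this condition, and it vanishes when the supports are disjoint.

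If $\alpha$ is a cycle, then $\alpha\cdot\beta$ is the sum of the winding numbers of $\alpha$ about the points of $\partial\beta$. It therefore vanishes if $\alpha$ is null-homologous in a set disjoint from $\partial\beta$, or if $\alpha$ lies in a tile whose interior is disjoint from $\partial\beta$.

\section{Main results}\label{SecMain}
\subsection{Saddles near the nodal set}\label{SecSad}
We begin with a statement about finite graphs. Let $G_+$ and $G_-$ be finite multigraphs with the same edge set $E$, and let $m=|E|$. For $\omega\subset E$, let $k_\pm(\omega)$ be the number of components of $G_\pm$ when only the edges of $\omega$ are kept. We say that $G_+$ and $G_-$ are \emph{dual up to $b$} if:
\begin{enumerate}[label=(D\arabic*)]
\item any two values of $\omega\mapsto k_+(\omega)-k_-(E\setminus\omega)+|\omega|$ differ by at most $b$;
\item for no $\omega$ and $e$ are the ends of $e$ joined both in $G_+$ by $\omega\setminus\{e\}$ and in $G_-$ by $E\setminus(\omega\cup\{e\})$.
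\end{enumerate}
Given $W\in\R^E$ and $t>0$, call $e$ \emph{undecided} if $|W_e|\le t$, its ends are not joined in $G_+$ by $\{e':W_{e'}>t\}$, and they are not joined in $G_-$ by $\{e':W_{e'}<-t\}$.

\begin{Prop}\label{PropGraph}
Let $G_+,G_-$ be dual up to $b$, and let $0<t\le1/2$. Let $W$ be a Gaussian vector with arbitrary mean, unit variances, and $|\mathrm{Cov}(W_e,W_{e'})|\le t^2$ for $e\ne e'$. Then the expected number of undecided edges is at most
\[
C\,t^2m\log(m+2)\log(1/t)+b,
\]
where $C$ is an absolute constant.
\end{Prop}

The trivial bound is $tm$. We shall collect the additional factor $t$ along a sequence of scales.

\begin{Def}
A $u$-saddle of a tile $Q$ is \emph{positively trivial} if its positive ports are joined by a path in $Q\cap\{f>u\}$. It is \emph{negatively trivial} if its negative ports are joined by a path in $Q\cap\{f<-u\}$. If it is neither, it is \emph{pivotal}. We write $M_u(f)$ for the number of cells of $Q$ which contain a pivotal $u$-saddle of $Q$.
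\end{Def}

\begin{Prop}\label{PropPiv}
For $u=R^{-1/3}$ we have $\E[M_u(f)]\ll u^2R^{2+21\eps}$.
\end{Prop}

The next result states that no element of $\HH$, even one depending on $f$, can concentrate near the unstable points. Let $\mathcal U_s$ be the set of cells in $B(0,5kR)$ at distance at most $1$ from an $s$-unstable point, and set
\[
\Theta_s:=\sup_{\norm v_\HH\le1}\ \sum_{C\in\mathcal U_s}\sup_Cv^2 .
\]
By \eqref{AH}, we always have $\Theta_s\ll R$.

\begin{Prop}\label{PropRes}
For $R^{-1/3}\le s\le R^{-1/6}$ we have $\E[\Theta_s]\ll sR^{1+2\eps}$.
\end{Prop}

\subsection{The number of long nodal lines}\label{SecCross}
\begin{Thm}\label{ThmMain}
For every $\eps>0$ there is a constant $C_\eps$ such that, for all $r\ge1$,
\[
\E[N_r^2]\le C_\eps\,r^{4/3+\eps}.
\]
\end{Thm}

\begin{Rem}
\begin{enumerate}[label=\textbf{(\alph*)}]
\item By a covering argument, the same bound holds for the number of disjoint nodal arcs of diameter at least $cr$ in $B(0,r)$, for any fixed $c>0$. It applies in particular to the crossings of a rectangle of fixed shape, in either direction.
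\item No deterministic statement of this kind is true: the solution $\cos x_1$ has of the order of $r$ crossings.
\end{enumerate}
\end{Rem}

\subsection{Applications to nodal domains}\label{SecApp}
Bounded nodal domains correspond bijectively to closed nodal lines, through their outer boundaries. Anchor each closed nodal line at its lexicographically smallest point. By stationarity, there is a measure $\nu$ on closed curves modulo translation such that $\nu(A)$ is the expected number of nodal lines with shape in $A$ anchored in a set of unit area. By the Faber--Krahn inequality, $\nu$ is finite and the diameters are bounded below. The total mass $c_{NS}$ of $\nu$ is the Nazarov--Sodin constant, which is positive \cite{NS16}.

\begin{Cor}\label{CorExp}
For every $\eps>0$ and $r\ge1$, the following bounds hold.
\begin{enumerate}[label=\rm(\roman*)]
\item (Diameters) $\nu\{\gamma:\diam\gamma\ge r\}\ll r^{-4/3+\eps}$.
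\item (Half-plane) The expected number, per unit length, of zeros on the horizontal axis whose nodal arc in the upper half-plane reaches height $r$ is $O(r^{-1/3+\eps})$.
\item (Nesting) The expected number of closed nodal lines in $B(0,r)$ which surround the origin is $O(r^{2/3+\eps})$.
\end{enumerate}
\end{Cor}

The percolation picture predicts the orders $r^{-2}$, $r^{-1}$ and $\log r$. Counting zeros on lines gives $r^{-1}$, $1$ and $r$.

\begin{Thm}\label{ThmNS}
Let $D$ be a convex body with non-empty interior, and let $\mathcal N(rD)$ be the number of nodal domains of $f$ contained in $rD$. For every $\eps>0$, as $r\to\infty$,
\[
\E[\mathcal N(rD)]=c_{NS}\,|D|\,r^2-c_\partial\per(D)\,r+O_D(r^{2/3+\eps}),
\]
where $c_\partial:=\frac1{2\pi}\int\per(\conv\gamma)\,\nu(d\gamma)\in(0,\infty)$ does not depend on $D$.
\end{Thm}

\section{Proofs of main results}\label{SecProofs}
\subsection{Proofs of Section \ref{SecSad}}
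\subsubsection*{Proof of Proposition \ref{PropGraph}}
Write $W=w+Y$, where $Y$ is centred with covariance matrix $\Gamma$. Set
\[
\Delta_0:=t^2m\log(m+2)\log(1/t),\qquad F_\pm(s):=\E\big[k_\pm(\{e:\pm W_e>s\})\big].
\]

\noindent\underline{\textit{Step 1: independent weights.}} Let $\xi$ be a standard Gaussian vector in $\R^E$, independent of $Y$. For $\theta\in(0,1]$ and $y\in\R^E$, put
\[
H_\theta(y):=\E\big[k_+(\{e:y_e+\sqrt\theta\,\xi_e>0\})\big].
\]
This function is affine in each of the probabilities $\Phi(y_e/\sqrt\theta)$. Adding an edge changes $k_+$ by $0$ or $-1$, and this increment is non-decreasing in the set of the other edges. Hence
\begin{equation}\label{Super}
|\partial_e^2H_\theta|\le C/\theta,\qquad \partial_e\partial_{e'}H_\theta\ge0\quad(e\ne e').
\end{equation}

For a set of vertices $V$, let $E(V)$ be the set of edges with an end in $V$, and let $S_V:=\sum_{e\in E(V)}\xi_e$. The event that $V$ is a component depends only on the variables indexed by $E(V)$. We differentiate its probability twice in the direction $\mathbf 1=(1,\dots,1)$ and sum over $V$. This gives
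\begin{equation}\label{AKN}
\sum_{e,e'}\partial_e\partial_{e'}H_\theta=\frac1\theta\,\E\Big[\sum_{V\text{ component}}\big(S_V^2-|E(V)|\big)\Big].
\end{equation}

Explore the component $V$ of a vertex, revealing the edges of $E(V)$ one at a time and then the remaining edges. In this order the variables $\xi_e$ are again independent standard Gaussians, and $S_V$ is the sum of the first $|E(V)|$ of them. Let $T$ be the maximum of $j^{-1}(\text{$j$-th partial sum})^2$ over $j\le m$ and over the at most $2m$ non-isolated starting vertices. Then $\E[T]\le C\log(m+2)$. Since $\sum_V|E(V)|\le2m$, we have $\sum_VS_V^2\le2mT$. With \eqref{Super} and \eqref{AKN}, we obtain, uniformly in $y$,
\begin{equation}\label{Mass}
\sum_{e,e'}|\partial_e\partial_{e'}H_\theta|\le\frac C\theta\,m\log(m+2).
\end{equation}

\noindent\underline{\textit{Step 2: interpolation.}} Let $F_\theta(s):=\E[H_\theta(w-s\mathbf 1+\sqrt{1-\theta}\,Y)]$. Gaussian integration by parts gives
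\[
\partial_\theta F_\theta=-\frac12\sum_{e\ne e'}\Gamma_{ee'}\,\E[\partial_e\partial_{e'}H_\theta].
\]
By \eqref{Mass}, $|F_1-F_{t^4}|\le C\Delta_0$. Replacing $Y$ by $\sqrt{1-\theta}\,Y+\sqrt\theta\,\xi$ changes the state of a given edge with probability $O(\sqrt\theta)$, so that $|F_{t^4}-F_+|\le Ct^2m$. Finally, $|F_1''|\le Cm\log(m+2)$ by \eqref{Mass}. Thus $F_+$ is within $C\Delta_0$ of an affine function on $[-4t,4t]$. The same argument applies to $F_-$, and
\begin{equation}\label{Affine}
F_\pm(4t)-F_\pm(2t)=F_\pm(t)-F_\pm(-t)+O(\Delta_0).
\end{equation}

\noindent\underline{\textit{Step 3: counting.}} Let $n_0$ be the number of edges with $|W_e|\le t$. Let $n_\pm$ be the number of those whose ends are not joined in $G_\pm$ by $\{\pm W>t\}$. By (D2), each of the $n_0$ edges is counted in $n_+$ or in $n_-$. The number of undecided edges is therefore $n_++n_--n_0$.

Let $A_e$ be the event that $W_e\in[2t,4t]$ and that the ends of $e$ are not joined in $G_+$ by $\{W>2t\}\setminus\{e\}$. The shift by $3t\,\Gamma_{\cdot e}$ adds $3t$ to $W_e$ and moves the other coordinates by at most $3t^3\le t$. Hence, if $e$ is counted in $n_+$, then $W+3t\,\Gamma_{\cdot e}\in A_e$. By the Cameron--Martin formula, this has probability
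\[
\E\big[\mathbf 1_{A_e}\exp(3tY_e-9t^2/2)\big]\le\Prob(A_e)+\int_I|\Phi'(z-3t)-\Phi'(z)|\,dz\le\Prob(A_e)+Ct^2,
\]
where $I=[2t-w_e,4t-w_e]$. Almost surely, every edge for which $A_e$ holds is a bridge of $\{W>2t\}$ and is absent from $\{W>4t\}$. It follows that
\[
\E[n_+]\le F_+(4t)-F_+(2t)+Ct^2m,
\]
and similarly for $n_-$. On the other hand, (D1) applied to $\{W>t\}$ and $\{W>-t\}$ gives
\[
F_+(t)-F_+(-t)+F_-(t)-F_-(-t)\le\E[n_0]+b.
\]
Together with \eqref{Affine}, this yields $\E[n_++n_--n_0]\le C\Delta_0+b$. \qed

\subsubsection*{Proof of Proposition \ref{PropPiv}}
By stationarity we may take $Q=[0,R]^2$. Put
\[
t:=R^{-\eps},\qquad \tau:=2u/t,\qquad \sigma:=10\Lambda\tau=20\Lambda R^\eps u .
\]
We shall prove that, whenever $R^{-1/3}\le u$ and $\sigma\le R^{-8\eps}$,
\begin{equation}\label{Rec}
\E[M_u]\ll t^2\Lambda^2\,\E[M_\sigma]+u^2R^{2+12\eps}.
\end{equation}
This suffices. Indeed, $\mu(u):=\E[M_u]/(uR)^2$ then satisfies $\mu(u)\ll\Lambda^4\mu(\sigma)+R^{12\eps}$. Starting from $R^{-1/3}$, after at most $1/\eps$ iterations we reach a scale in $[R^{-10\eps},R^{-8\eps}]$, at which $\mu\le R^{20\eps}$ trivially.

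To prove \eqref{Rec}, write $f=\sqrt{1-\tau^2}\,f_0+\tau g$, where $f_0$ and $g$ are independent random plane waves. By \eqref{Good}, it is enough to bound $M_u(f)$ on the event that $f,f_0,g\in\G$. On this event, $f-f_0$ and its first two derivatives are bounded by $\sigma/5$. In Steps 1 and 2, saddles, discs and ports refer to $f_0$ at scale $\sigma$.

\medskip\noindent\underline{\textit{Step 1: two graphs determined by $f_0$.}} A saddle of $Q$ is \emph{crowded} if another one lies within distance $t^{-4}$. Let $B_0$ be the union of the cells of $Q$ within distance $5$ of $\partial Q$ or within distance $1$ of a $\sigma$-flat point. A saddle of $Q$ is \emph{retained} if it is not crowded and its closed disc avoids $B_0$. Let $B$ be the union of $B_0$ and of the closed discs of the other saddles of $Q$. Set
\[
b:=C\Lambda^2\big(\#\{\text{cells of }B_0\}+\#\{\text{crowded saddles}\}\big).
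\]
A cell meets the disc of at most one saddle which is not crowded. Hence, for a suitable $C$, the number $b$ bounds both the number of cells meeting $B$ and the number of arcs of constant sign of $f_0$ on $\partial B$. By Lemma \ref{LemApp},
\begin{equation}\label{Eb}
\E[b\,\mathbf 1_{\{f_0\in\G\}}]\ll\Lambda^2R+\sigma^2R^{2+9\eps}\ll u^2R^{2+12\eps}.
\end{equation}

Remove $B$ and the retained discs from $Q$. The vertices of $G_\pm$ are the components of $\{\pm f_0>0\}$ in the remaining set. Each retained saddle defines an edge of $G_+$, between the components of its positive ports. It also defines an edge of $G_-$, between the components of its negative ports.

Call an edge \emph{open} if it is kept in $G_+$ and deleted from $G_-$, and \emph{closed} in the opposite case. We freeze the positively trivial saddles in the open state and the remaining negatively trivial ones in the closed state, contracting the edges which are kept. The free edges form the set $E$ of retained pivotal saddles, and $m=|E|\le M_\sigma(f_0)$.

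These graphs are dual up to $b$. To see this, let $\omega\subset E$ be the set of open free edges. Colour $Q$ by the sign of $f_0$ outside the retained discs, and colour the complement of $Q$ in the sphere negatively. In each retained disc, join the four boundary zeros by two disjoint chords, so as to connect the positive arcs if the edge is open and the negative arcs if it is closed.

Let $K_\pm(\omega)$ be the number of components of each colour. The Euler characteristic of the positive region equals $K_+-K_-+1$, and it drops by one when an edge is opened. Thus $K_+-K_-+|\omega|$ is constant. The components of each colour in $Q\setminus B$ are counted by $k_+(\omega)$ and $k_-(E\setminus\omega)$. The full picture is obtained from them by gluing a fixed picture along at most $b$ arcs. This gives (D1). Property (D2) holds because two disjoint paths outside a disc cannot join alternating points of its boundary.

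\medskip\noindent\underline{\textit{Step 2: connections in the graphs are connections for $f$.}} For $e\in E$, located at $x_e$, let $W_e:=f(x_e)/\tau$. Conditionally on $f_0$, this is a Gaussian vector with unit variances. Its covariances are at most $t^2$ in absolute value, because the points $x_e$ are $t^{-4}$-separated.

We claim that two positive ports which are joined in $G_+$ by $\{W>t\}$ are also joined in $Q\cap\{f>u\}$. There are three kinds of steps to consider.
\begin{itemize}
\item Two ports in the same original vertex are joined by a path to which Lemma \ref{LemLoc}(iv) applies, for $f_0$ and $\sigma$. Its image under $\psi$, together with the trajectories of the two ports, lies in $Q\cap\{f_0>\sigma\}\subset\{f>u\}$.
\item The positive ports of a frozen open edge are joined in $Q\cap\{f_0>\sigma\}$ by definition.
\item If $W_e>t$, then on the positive diagonal of $x_e$ we have $f\ge\tau W_e-\tau\Lambda\delta(\sigma)>\tau t/2=u$, because $\delta(\sigma)\le t^2$.
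\end{itemize}
The same holds with the signs reversed. Consequently, unless a retained saddle is an undecided edge, its positive ports are joined in $Q\cap\{f>u\}$ or its negative ports are joined in $Q\cap\{f<-u\}$.

\medskip\noindent\underline{\textit{Step 3: conclusion.}} Let $x'$ be a pivotal $u$-saddle of $f$ in $Q$ which is not in $B$. It is $\sigma$-unstable for $f_0$. By Lemma \ref{LemLoc}(i), it lies within $o(\delta(\sigma))$ of a retained saddle $x$ of $f_0$. In the disc of $x$ we have $\Hess f=\Hess f_0(x)+o(\eta(\sigma))$. The eigenvectors at $x'$ can therefore be chosen so that $e'_\pm=e_\pm+o(1)$.

Along the segment from the port $x'+\delta(u)e'_+$ to $x'+\frac12\delta(\sigma)e'_+$, the function $f$ increases. Along the segment from there to $x+\delta(\sigma)e_+$, we have $f_0\ge\eta(\sigma)\delta(\sigma)^2/10>\sigma$. So each positive port of $x'$ is joined in $\{f>u\}$ to the corresponding port of $x$, and likewise for the negative ports in $\{f<-u\}$. Since $x'$ is pivotal, Step 2 shows that $x$ is an undecided edge. Hence
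\[
M_u(f)\le b+4\,\#\{\text{undecided edges}\}.
\]
We apply Proposition \ref{PropGraph} conditionally on $f_0$ and use \eqref{Eb} to obtain \eqref{Rec}. \qed

\subsubsection*{Proof of Proposition \ref{PropRes}}
Let $\xi(x)$ be an orthonormal basis, chosen in a translation covariant way, of the Gaussian space spanned by the derivatives of $f$ at $x$ of order at most $5$.

\begin{Lem}\label{LemDec}
There is $L=L(\eps)$ with the following property. Let $x_1,\dots,x_j$, with $2\le j\le4$, satisfy $d_i:=\min_{i'\ne i}|x_i-x_{i'}|\ge L$ for all $i$. Let $G_1,\dots,G_j$ be bounded functions, and assume that $G_i$ is even and centred for $i\in I$. Then
\[
\Big|\E\Big[\prod_{i=1}^jG_i(\xi(x_i))\Big]\Big|\ll\prod_{i=1}^j\norm{G_i(\xi(0))}_{1+\eps}\ \prod_{i\in I}d_i^{-1/2}.
\]
\end{Lem}
\begin{proof}
The cross-covariance block of $\xi(x_i)$ and $\xi(x_{i'})$ has norm $O(|x_i-x_{i'}|^{-1/2})$. Multiply it by $z_iz_{i'}$, where $z_i\in\C$ and $|z_i|\le c\,d_i^{1/4}$. The resulting matrix is within $O(c^2)$ of the identity.

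Let $F(z)$ be the integral of $\prod G_i$ against the corresponding complex Gaussian density. This function is holomorphic, and the density is bounded by $C\exp(Cc^2\sum_i|\xi_i|^2)$ times the standard one. If $c$ is small in terms of $\eps$, H\"older's inequality gives $|F|\ll\prod\norm{G_i(\xi(0))}_{1+\eps}$.

For $i\in I$, the function $F$ is even in $z_i$ and vanishes at $z_i=0$. Thus $F(z)/\prod_{i\in I}z_i^2$ is holomorphic. If $L\ge c^{-4}$, the maximum principle bounds it at $z=(1,\dots,1)$ as required.
\end{proof}

We may take $L$ to be an integer. Let $h:=1/\lfloor R^{1/12}\rfloor$ and $\mathcal X:=h\Z^2\cap B(0,6kR)$. For $x\in\mathcal X$, let $T_x$ be the Taylor polynomial of $f$ at $x$ of order $5$. Let $w_x$ be the indicator of the event that the derivatives of order at most $5$ at $x$ are bounded by $\Lambda$, and that $|T_x|\le3s$ and $|\nabla T_x|\le3s$ at some point of $B(x,h)$. This is an even function of $\xi(x)$.

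If $w_x=1$, then $|T_x|\ll\Lambda s$ and $|\nabla T_x|\ll\Lambda\sqrt s$ at one of the $O(h^2/s)$ points of a fixed $\sqrt s$-net of $B(x,h)$. At such a point the vector $(T_x,\nabla T_x)$ has a bounded density. Therefore
\[
\E[w_x]\le q:=C\Lambda^3sh^2,\qquad\text{and}\qquad q\ge R^{-1/2}.
\]

Let $f\in\G$. Since $\Lambda h^5=o(s)$, every $s$-unstable point in $B(0,5kR+1)$ is within distance $h$ of some $x\in\mathcal X$ with $w_x=1$. By \eqref{AH} and the unitarity of translations,
\begin{equation}\label{Op}
\Theta_s\ll\sup_{\norm v_\HH\le1}\int_{B(0,5)}\sum_{x\in\mathcal X}w_x\,v(x+y)^2\,dy\ll\Big\|\sum_{x\in\mathcal X}w_x\,K_x\otimes K_x\Big\| .
\end{equation}
Split $\mathcal X$ into $O(h^{-2})$ classes modulo $L\Z^2$, and fix one class $\mathcal X'$. By \eqref{AH}, the mean of the sum over $\mathcal X'$ has norm $O(qR)$. Let $A$ be the centred sum, and let $\tilde w_x:=w_x-\E[w_x]$. With $x_5=x_1$,
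\[
\E[\Tr A^4]=\sum_{x_1,\dots,x_4\in\mathcal X'}\E\Big[\prod_{i=1}^4\tilde w_{x_i}\Big]\prod_{i=1}^4J_0(|x_i-x_{i+1}|).
\]

Fix the pattern of coincidences among the $x_i$, and let $j$ be the number of distinct points. Put $\kappa(x):=(1+|x|)^{-1/2}$. The powers of $\tilde w_x$ have $L^{1+\eps}$ norm $O(qR^\eps)$. We apply Lemma \ref{LemDec}, with $I$ the set of points occurring once, and bound $d_i^{-1/2}$ by $C\sum_{i'\ne i}\kappa(x_i-x_{i'})$. Each summand is then at most $C(qR^\eps)^j$ times a bounded sum of products of factors $\kappa$. Each product runs over the edges of a multigraph on the $j$ points, made of the non-loop edges of the $4$-cycle and of one edge issued from each point of $I$.

Each of these two families of edges is a union of two forests. The average of $\prod\kappa^4$ over the positions of the vertices of a forest with $n$ edges is $O((\Lambda R^{-2})^n)$. By H\"older's inequality, a multigraph with $n$ edges thus contributes $O(\Lambda^2(qR^\eps)^jR^{2j-n/2})$. We have $n=8$ if $j=4$, $n\ge5$ if $j=3$, and $n\ge2$ if $j=2$. Hence
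\[
\E[\Tr A^4]\ll\Lambda^2R^{4\eps}\big(q^4R^4+q^3R^{7/2}+q^2R^3+qR^2\big)\ll\Lambda^2R^{4\eps}(qR)^4,
\]
where we used $q\ge R^{-1/2}$. So $\E\norm A\ll\Lambda qR^{1+\eps}$. Summing over the classes in \eqref{Op}, and using \eqref{Good}, we get $\E[\Theta_s]\ll\Lambda^4sR^{1+\eps}$. \qed

\subsection{Proofs of Section \ref{SecCross}}
\subsubsection*{Types of crossings}
Let $r=kR$. Each component counted by $N_r$ is a simple arc from the inner circle to the outer one. Call it \emph{thin} if it meets at most $10^{-3}k^2$ tiles, and \emph{thick} otherwise.

Consider a thin arc. Let $P$ and $P'$ be the tiles containing its initial and final points, and let $p,p'$ be their centres, so that $|p-p'|\ge r/2$. Let $\alpha$ be the subarc between the last visit to $P$ and the next visit to $P'$. We call it the \emph{trimmed} arc. Let $S$ be the union of the tiles which meet $\alpha$, and let $\hat\alpha$ be the path from $p$ to $p'$ obtained by adding two segments to $\alpha$. The \emph{type} of the arc consists of $P$, $P'$, $S$ and the class of $\hat\alpha$ in $H_1(S,\{p,p'\};\Z/2\Z)$. The number of types is bounded in terms of $k$ alone.

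The following lemma is related to the fact that the sum of two non-parallel planar continua has interior points, see \cite{BJJ19}.

\begin{Lem}\label{LemType}
For every type there is a rigid motion $\iota$ such that
\begin{equation}\label{Far}
\dist(\{p,p'\},\iota S)>5R,\qquad\dist(\{\iota p,\iota p'\},S)>5R,
\end{equation}
and $\alpha\cdot\iota\beta=1$ for any two trimmed arcs $\alpha,\beta$ of this type.
\end{Lem}
\begin{proof}
Let $\mathbb L$ be the lattice generated by $p'-p$ and $i(p'-p)$. The torus $\C/\mathbb L$ has area at least $r^2/4$. The closed $5R$-neighbourhood $S^*$ of $S$ has area at most $0.121\,r^2$. So there is a point $z$ whose class lies in the image of neither $S^*-ip$ nor $p-iS^*$. For every $\lambda\in\mathbb L$, the motion $\iota_\lambda(y):=iy+z+\lambda$ then satisfies \eqref{Far}.

Fix a trimmed arc $\alpha_0$ of the given type. The paths $\hat\alpha_0$ and $\iota_0\hat\alpha_0$ project to closed curves representing a basis of the homology of the torus. Their intersection number on the torus is therefore $1$, that is,
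\[
\sum_{\lambda\in\mathbb L}\hat\alpha_0\cdot\iota_\lambda\hat\alpha_0=1 .
\]
Choose $\iota=\iota_\lambda$ corresponding to a non-zero term. The cycles $\hat\alpha+\hat\alpha_0$ and $\hat\beta+\hat\alpha_0$ are null-homologous in $S$. By \eqref{Far},
\[
\hat\alpha\cdot\iota\hat\beta=\hat\alpha_0\cdot\iota\hat\beta=\hat\alpha_0\cdot\iota\hat\alpha_0=1 .
\]
Again by \eqref{Far}, the segments added to either arc do not meet the other path, so they can be removed.
\end{proof}

\subsubsection*{Two nearby waves with transversal nodal lines}
Fix a type, and let $\iota$ be given by Lemma \ref{LemType}. Let $X(f)$ be the number of thin arcs of $f$ of this type. Put $u:=R^{-1/3}$. A cell in $B(0,5r)$ is \emph{marked} if it is within distance $6$ of the boundary of a tile, of a $u$-flat point, or of a pivotal $u$-saddle of a tile. Define
\[
\Xi(f):=\#\{\text{marked cells}\}+\sum_ss^{-2}\Theta_s+R^{4/3},
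\]
where $s$ runs over the numbers $2^ju\le R^{-1/6}$ with $j\ge1$. Propositions \ref{PropPiv} and \ref{PropRes} and Lemma \ref{LemApp} give
\begin{equation}\label{Xi}
\E[\Xi]\ll R^{4/3+21\eps}.
\end{equation}

\begin{Lem}\label{LemProd}
Let $v\in\HH$, and assume that $f$ and $f':=f+v$ belong to $\G$. Then
\[
X(f)\,X(f'\circ\iota)\ll\Lambda^4\,\big(1+\norm v_\HH^2\big)\,\Xi(f).
\]
\end{Lem}
\begin{proof}
Let $\mathcal A$ be the family of trimmed arcs counted by $X(f)$. Let $\mathcal B$ be the image under $\iota$ of the family counted by $X(f'\circ\iota)$. Then $\mathcal B$ consists of disjoint nodal arcs of $f'$, and $\alpha\cdot\beta=1$ for all $(\alpha,\beta)\in\mathcal A\times\mathcal B$. Below, saddles and discs are those of the tiles, for $f$ at scale $u$.

\medskip\noindent\underline{\textit{Step 1: avoiding trivial saddles.}} Let $\alpha\in\mathcal A$. Each passage of $\alpha$ through the disc of a saddle $x$ joins two of the four boundary zeros. If they bound the same positive arc of the circle, replace the passage by this arc. Otherwise the passage meets the negative diagonal, so that $f(x)\ge0$. We then replace it by two pieces of the positive arcs and the positive diagonal. After reduction modulo $2$, we obtain a chain $\alpha_1\subset\{f\ge0\}$ whose trace on each open disc is either empty or the positive diagonal.

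Suppose that $x$ is negatively trivial. Its negative diagonal and a path in $\{f<-u\}$ form a cycle $c$ in the tile of $x$. The points of $\partial\alpha_1$ lie on boundaries of tiles, so $c\cdot\alpha_1=0$. If $\alpha_1$ contained the positive diagonal of $x$, it would meet $c$ exactly once, transversally. Hence it does not contain this diagonal.

Finally, for each positively trivial saddle whose diagonal is in $\alpha_1$, replace the diagonal by a \emph{detour}, that is, a path between the two ports which lies in $\{f>u\}$ and in the same tile. Call the result $\alpha_2$. A point of $\alpha_2$ at which $f\le u$ lies either outside all discs or in the disc of a pivotal saddle.

The chain $\alpha_2$ differs from $\alpha$ by cycles, each contained in a tile of $S$. Moreover, the flow defining $\psi$ moves points by at most $1$. By \eqref{Far},
\begin{equation}\label{Meet}
\psi(\alpha_2)\cdot\beta=\alpha_2\cdot\beta=\alpha\cdot\beta=1\qquad\text{for all }\beta\in\mathcal B .
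\end{equation}

\noindent\underline{\textit{Step 2: multiplicities.}} A cell meets $O(\Lambda^2)$ arcs of $\mathcal A$ or of $\mathcal B$, since each of them accounts for a zero on its boundary. We claim that it also meets only $O(\Lambda^2)$ of the chains $\alpha_2$. Apart from its detours, $\alpha_2$ is within distance $1$ of $\alpha$, so only the detours need attention.

Let $\Omega$ be the sphere with the interiors of $P$ and $P'$ removed. The arcs of $\mathcal A$ are disjoint crosscuts joining the two boundary components of the annulus $\Omega$. Hence the closure of each component of their complement in $\Omega$ meets at most two of them. The same is then true of each component $V$ of $\Omega\cap\{f>0\}$. A detour of $\alpha$ lies in such a component $V$, and the closure of $V$ meets $\alpha$, through a positive arc of the circle.

At most $O(\Lambda^2)$ components $V$ meet the boundary of a given cell. If instead $V$ is contained in the interior of the cell, then $\alpha$ itself meets the cell. This proves the claim. It follows that a cell meets $O(\Lambda^2)$ of the chains $\psi(\alpha_2)$.

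\medskip\noindent\underline{\textit{Step 3: locating the intersections.}} By \eqref{Meet}, for each pair $(\alpha,\beta)$ there is a point $y=\psi(y_0)\in\beta$ with $y_0\in\alpha_2$. Since $f'(y)=0$, we have $f(y)=|v(y)|$. By Step 2, a given cell contains $y$ for $O(\Lambda^4)$ pairs. It remains to count the cells which can occur.
\begin{itemize}
\item If $f(y)\le u$, then $f(y_0)\le u$. By Step 1 and Lemma \ref{LemLoc}(iv), the cell of $y$ is marked.
\item If $s/2<f(y)\le s$ for one of the values $s$ in the definition of $\Xi$, then the cell belongs to $\mathcal U_s$ by Lemma \ref{LemLoc}(iii), and $\sup v^2>s^2/4$ on it. There are at most $4s^{-2}\Theta_s\norm v_\HH^2$ such cells.
\item Otherwise $|v(y)|>R^{-1/6}/2$. By \eqref{AH}, there are $O(R^{4/3}\norm v_\HH^2)$ such cells.
\end{itemize}
Adding the three contributions proves the lemma.
\end{proof}

\subsubsection*{Proof of Theorem \ref{ThmMain}}
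\noindent\underline{\textit{Thin arcs.}} Let $x\ge1$ and $\pi_x:=\Prob(X\ge x)$, and assume that $\pi_x\ge R^{-50}$. The sets
\[
A:=\G\cap\{X\ge x\}\cap\{\Xi\le4\,\E[\Xi]/\pi_x\},\qquad A':=\G\cap\{f':X(f'\circ\iota)\ge x\}
\]
both have probability at least $\pi_x/2$. This follows from \eqref{Good}, Markov's inequality and the invariance of the law of $f$ under rigid motions. By \eqref{Iso}, there exist $f\in A$ and $v\in\HH$ with $f+v\in A'$ and $\norm v_\HH^2\ll\Lambda$. Lemma \ref{LemProd} and \eqref{Xi} give $x^2\ll\Lambda^5R^{4/3+21\eps}/\pi_x$. Therefore, for all $x\ge1$,
\[
\Prob(X\ge x)\ll\Lambda^5R^{4/3+21\eps}x^{-2}+R^{-50}.
\]
We use this bound for $x\le R^2$, and $\norm{N_r}_4\ll R$ for larger $x$. This gives $\E[X^2]\ll R^{4/3+22\eps}$. After summing over the types, the number of thin arcs has $L^2$ norm $O(R^{2/3+11\eps})$.

\medskip\noindent\underline{\textit{Thick arcs.}} For a tile $Q$, let $N_R(Q)$ be the translate of $N_R$ centred at the centre of $Q$. An arc counted by $N_r$ which meets $Q$ contains one of the crossings counted by $N_R(Q)$, and distinct arcs contain distinct crossings. At most $25k^2$ tiles meet the annulus $\{r\le|x|\le2r\}$. The number of thick arcs is at most $10^3k^{-2}\sum_QN_R(Q)$, the sum being over these tiles. Its $L^2$ norm is thus at most $C_0\norm{N_R}_2$, where $C_0=25\cdot10^3$ does not depend on $k$.

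\medskip\noindent\underline{\textit{Induction on scales.}} We have proved that, for all large integers $R$,
\[
\norm{N_{kR}}_2\le C_0\norm{N_R}_2+O(R^{2/3+11\eps}).
\]
Choose $k$ with $k^{2/3}\ge2C_0$. By induction, $\norm{N_r}_2\ll r^{2/3+11\eps}$ when $r$ is a power of $k$.

For general large $r$, let $r'$ be a power of $k$ in $[r/(10k),r/10]$, and cover the circle of radius $r$ by $O(1)$ discs of radius $r'$. Then $N_r$ is bounded by a sum of $O(1)$ translates of $N_{r'}$. For bounded $r$ it suffices to count the zeros on the inner circle by Jensen's formula. Since $\eps$ is arbitrary, the theorem follows. \qed

\subsection{Proofs of Section \ref{SecApp}}
\subsubsection*{Proof of Corollary \ref{CorExp}}
We may assume that $r\ge5$. A closed nodal line of diameter at least $r$ which is anchored in $B(0,r/5)$ contains a crossing counted by $N_{r/5}$. Hence $\pi(r/5)^2\,\nu\{\diam\ge r\}\le\E[N_{r/5}]$, which gives (i).

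For (ii), consider the zeros in $(-r/2,r/2)$ whose arcs reach height $r$, and stop each arc when it first does so. These arcs contain distinct crossings counted by $N_{r/2}$. The intensity is therefore at most $\E[N_{r/2}]/r$.

For (iii), a line which surrounds the origin and has diameter in $[d,2d]$ is anchored in $B(0,2d)$. By (i), the expected number of such lines is $O(d^{2/3+\eps})$. We sum over dyadic $d\le2r$. \qed

\subsubsection*{Proof of Theorem \ref{ThmNS}}
For convex bodies $K$ and $C$, let $K\ominus C:=\{x:x+C\subset K\}$, and let $V(K,C)$ be the mixed area. By the definition of $\nu$ and the convexity of $D$,
\begin{equation}\label{Camp}
\E[\mathcal N(rD)]=\int|rD\ominus\conv\gamma|\,\nu(d\gamma).
\end{equation}
Put $K=rD$, $C=\conv\gamma$ and $d=\diam\gamma$. After translations, $B(0,\rho)\subset D$ for some $\rho>0$, and $0\in C$. Then $V(K,C)\ll_D rd$.

Suppose first that $d<\rho r$. For $0\le s\le1$ we have $(1-d/(\rho r))K\subset K\ominus sC\subset K$. The formula for relative inner parallel bodies \cite[Section 7.5]{Sch14} states that
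\[
|K|-|K\ominus C|=2\int_0^1V(K\ominus sC,C)\,ds .
\]
By the monotonicity of mixed areas, the right-hand side is $2V(K,C)+O_D(d^2)$. If $d\ge\rho r$, then $|K|$, $|K\ominus C|$ and $V(K,C)$ are all $O_D(rd)$. In both cases,
\[
|rD\ominus C|=r^2|D|-2r\,V(D,C)+O_D\big(\min(d^2,rd)\big).
\]

By Corollary \ref{CorExp}(i), the diameter is $\nu$-integrable and $\int\min(d^2,rd)\,d\nu\ll r^{2/3+\eps}$. The measure $\nu$ is rotation invariant, and the average of $V(D,C)$ over the rotations of $C$ is $\per(D)\per(C)/(4\pi)$. Inserting these facts in \eqref{Camp} proves the theorem. \qed

\appendix
\section{Flat points and crowded saddles}\label{App}
\begin{Lem}\label{LemApp}
Let $u$ be as in \eqref{Scales}. On the event $\{f\in\G\}$, consider the number of cells in $B(0,10kR)$ containing a $u$-flat point, and the number of $u$-saddles in $B(0,10kR)$ within distance $R^{4\eps}$ of another one. Both have expectation $O(\Lambda^6u^2R^{2+8\eps})$.
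\end{Lem}
\begin{proof}
\underline{\textit{Flat points.}} Take a grid of mesh $\sqrt{u/\eta}\le\eta$. At a grid point nearest to a flat point,
\[
|f|\ll\Lambda u,\qquad|\nabla f|\ll\Lambda\sqrt{u\eta},\qquad\norm{\Hess f}\ll\Lambda\eta .
\]
The Gaussian vector $(f,\nabla f,\partial_1^2f-\partial_2^2f,\partial_1\partial_2f)$ is non-degenerate, so this has probability $O(\Lambda^5u^2\eta^3)$. There are $O(R^2\eta/u)$ grid points, and $u\eta^4=u^2R^{4\eps}$.

\medskip\noindent\underline{\textit{A two-point density.}} For $|x-y|=d$, the density of $(f(x),\nabla f(x),f(y),\nabla f(y))$ is $O(\max(1,d^{-5}))$. Indeed, this vector is non-degenerate for every $d>0$, because the six functions $1,\theta_1,\theta_2$ and $e^{id\theta_1}(1,\theta_1,\theta_2)$ are linearly independent on $\mathbb S^1$. Its two halves decorrelate as $d\to\infty$.

For small $d$, place $x$ and $y$ on the first axis. Pass to the four divided differences of $f$ at the nodes $x,x,y,y$ and to the two divided differences of $\partial_2f$ at $x,y$. This change of variables has Jacobian $d^{-5}$. As $d\to0$, the new vector converges to
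\[
\big(f,\ \partial_1f,\ \tfrac12\partial_1^2f,\ \tfrac16\partial_1^3f,\ \partial_2f,\ \partial_1\partial_2f\big),
\]
which is non-degenerate since $1,\theta_1,\theta_1^2,\theta_1^3,\theta_2,\theta_1\theta_2$ are linearly independent on $\mathbb S^1$.

\medskip\noindent\underline{\textit{Pairs of saddles.}} Consider two $u$-saddles at a distance in $[d,2d]$, where $d$ is dyadic. By Lemma \ref{LemLoc}(i), we may assume that $\delta\le d\le R^{4\eps}$. Let $d_*:=\min(d,1)$.

The gradient vanishes at both points. Hence, at each of them, the Hessian maps the unit vector along the segment joining them to a vector of norm $O(\Lambda d_*)$. Its trace is $O(u)$, so the whole Hessian is $O(\Lambda d_*)$.

Take a grid of mesh $\sqrt{u/d_*}=o(\delta)$. Distinct saddles have distinct nearest grid points. At the two grid points associated with our pair,
\[
|f|\ll\Lambda u,\qquad|\nabla f|\ll\Lambda\sqrt{ud_*}.
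\]
This has probability $O(\Lambda^6u^4d_*^{-3})$, and there are $O(R^2d^2d_*^2u^{-2})$ relevant pairs of grid points. The expected number of pairs of saddles is therefore $O(\Lambda^6u^2R^2d^2/d_*)$. Summing over $d$ completes the proof.
\end{proof}

\end{document}
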